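\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setenumerate[1]{label={(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\dom}{\mathcal D}
\newcommand{\cyl}{\mathcal C}
\newcommand{\Hs}{\mathcal H}
\newcommand{\HH}{\mathbf H}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\de}{\mathop{}\!\mathrm d}
\newcommand{\dk}{\frac{\de k}{(2\pi)^d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
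\newtheorem{cond}[thm]{Condition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Fluctuations of non-convex gradient interfaces]{Equilibrium fluctuations of gradient interfaces\\ with arbitrary non-convex interaction potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article determines the equilibrium fluctuations of the Langevin dynamics of the $\nabla\varphi$ interface model on $\Z^d$ without any convexity assumption. For every interaction potential with bounded second derivative and every ergodic gradient Gibbs measure with finite second moments, the diffusively rescaled time increments converge to a Gaussian process. This holds in every dimension, at every tilt and at every temperature. The limit is one component of a linear system of stochastic heat equations. If the variances of the rescaled field stay bounded, each limit point of the field itself is the sum of this component and an independent field which does not move. We deduce a necessary and sufficient criterion for Mosco convergence of the gradient forms towards that of a Gaussian free field. We verify it for the periodic states of even potentials with $V'(s)\geq\alpha s$, $s\geq0$. We also show that it fails for an explicit smooth, even potential on $\Z^2$. So the scalar stochastic heat equation, which G.~Giacomin, S.~Olla and H.~Spohn obtained for uniformly convex potentials, is not the universal limit. The proofs rest on a homogenisation theorem for the Witten Laplacian which uses only its non-negativity.
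\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gradient forms of interface models}

A reversible interface dynamic is encoded by a gradient-type Dirichlet form. By the theory of Kuwae and Shioya \cite{KS}, its scaling limit in equilibrium is a statement about Mosco convergence of such forms. For log-concave reference measures this statement follows from the weak convergence of the measures, as Ambrosio, Savar\'e and Zambotti have shown \cite{ASZ}. Grothaus and Wittmann \cite{GW,GW2} ask what can be done without log-concavity. They give sufficient conditions and verify them for Gaussian measures perturbed by a bounded, non-convex function of the height, extending a result of Bounebache and Zambotti \cite{BZ}. In these applications the interaction between different sites remains quadratic. The present article treats the case in which the interaction itself is non-convex.

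The standard model is the Ginzburg--Landau $\nabla\varphi$ interface \cite{FuS}. Its heights $\varphi(x)\in\R$, $x\in\Z^d$, have the formal Hamiltonian
\[
H(\varphi)\,=\,\sum_{x\in\Z^d}\sum_{j=1}^dV_j\big(\varphi(x+e_j)-\varphi(x)\big)
\]
and evolve according to
\begin{equation}\label{eq:sde}
\de\varphi_t(x)\,=\,-\frac{\partial H}{\partial\varphi(x)}(\varphi_t)\de t+\sqrt2\de B_t(x),\qquad x\in\Z^d,
\end{equation}
with independent Brownian motions $B(x)$. The dynamic is started from an ergodic gradient Gibbs measure $\mu$. The fluctuation field is, up to centring,
\[
\Phi^\eps_t(f)\,\approx\,\eps^{1+d/2}\sum_{x\in\Z^d}f(\eps x)\,\varphi_{t/\eps^2}(x).
\]
For uniformly convex potentials, Naddaf and Spencer \cite{NS} proved that the static field converges to a Gaussian free field. Giacomin, Olla and Spohn \cite{GOS} proved that the process converges to the stationary solution of the stochastic heat equation
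\begin{equation}\label{eq:she}
\partial_t\Phi\,=\,\operatorname{div}(a\nabla\Phi)+\sqrt2\,\xi ,
\end{equation}
where $\xi$ is space-time white noise and $a=\bar a$ is a matrix given by a variational formula, see \eqref{eq:var} below. Both proofs homogenise the Helffer--Sj\"ostrand operator \cite{HS}. It generates a random walk with jump rates $V_j''$, and this is where convexity enters.

\subsection{Non-convex interaction}

Much work has since gone into the static problem for non-convex potentials. Several ergodic states with the same tilt may coexist \cite{BK}. A free field limit is known for mixtures of centred Gaussians \cite{BS}, at high temperature \cite{CD} and at low temperature \cite{Hi}. Recently Buchholz, Cotar and Schweiger \cite{BCS} obtained it at all temperatures for even potentials with $V'(s)\geq\alpha s$ on $[0,\infty)$ and bounded $V''$. Much less is known about the dynamic. For $d=1$ the gradients are independent and the fluctuations are understood, see e.g.~\cite{CY}. For $d\geq2$ there is a hydrodynamic limit for a class of non-convex potentials \cite{DNV}. General convergence criteria for stationary dynamics are given in \cite{GW,LLTZ}. We know of no earlier result which identifies the equilibrium fluctuations of \eqref{eq:sde} for a non-convex potential in dimension $d\geq2$.

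We show that the dynamic problem can be solved for all potentials with bounded second derivative at once, without knowing the static limit. To each state $\mu$ we attach a Hilbert space $\K\subseteq L^2(\mu)$, which contains the constant function $1$, and non-negative operators $\fa(k)=\sum_{i,j}k_ik_j\fa_{ij}$ on $\K$. Theorem~\ref{thm:main} says that the increments $\Phi^\eps_t-\Phi^\eps_0$ converge to those of the component $\la U_t,1\ra_\K$ in the $\K$-valued system
\begin{equation}\label{eq:system}
\partial_tU\,=\,\sum_{i,j=1}^d\fa_{ij}\,\partial_i\partial_jU+\sqrt2\,\Xi,
\end{equation}
with $\Xi$ a $\K$-valued space-time white noise. No mixing, uniqueness, symmetry or spectral gap is assumed. In particular, points of phase coexistence and critical points are covered. Theorem~\ref{thm:dec} adds that the field itself can differ from this component only by an independent field which is constant in time.

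Theorem~\ref{thm:crit} characterises when \eqref{eq:system} reduces to \eqref{eq:she}. The static variance is asymptotically never smaller than that of the free field with the variational matrix $\bar a$. Mosco convergence to a Gaussian gradient form, with convergence of the variances, holds exactly when the two agree. We verify this for the periodic states of the potentials considered in \cite{BCS} (Theorem~\ref{thm:bl} and Proposition~\ref{prop:mono}). For these the static limit is due to \cite{BCS} and the dynamic limit is new.

The criterion can fail. Consider on $\Z^2$ the potential
\begin{equation}\label{eq:pot}
V(s)\,=\,-\log\sum_{n\in\Z}\exp\Big(-\frac\beta2(s-n)^2-\frac\kappa2n^2\Big),
\end{equation}
which is a quadratic function plus a smooth periodic one. For large $\beta$ and small $\kappa$ we construct a mixing state with zero tilt whose fluctuation process does not converge to a stationary solution of \eqref{eq:she}, for any matrix $a$ and along any subsequence (Theorem~\ref{thm:counter}). Heuristically, the interface is a rough integer-valued surface of stiffness $\kappa$ plus an elastic field of stiffness $\beta$. The first governs the variance and the second governs the initial relaxation.

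The main new observation is that ellipticity is not needed for homogenisation. The Helffer--Sj\"ostrand operator is a Witten Laplacian on one-forms, and as such it is non-negative whatever the sign of $V_j''$, see \cite{Sj}. After a Bloch transform it becomes a smooth family of non-negative operators. Non-negativity for both signs of the wave vector already yields the estimate which one normally gets from ellipticity (Lemma~\ref{lem:germ}). The limit $\fa(k)$ is analogous to the spectral germ of Birman and Suslina \cite{BSu}, but here zero need not be an isolated eigenvalue. Gaussianity then follows from a martingale argument and from Stein's identity, used in the manner of \cite{NP}.

Two limitations should be stated. The second derivative of the potential has to be bounded, as in \cite{GOS}. In the example \eqref{eq:pot} we prove that either further components of \eqref{eq:system} or a time-independent field must be present, but we do not decide which. Nor do we need, or prove, convergence of the static field there.

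\subsection{Outline}

Section~\ref{sec:witten} contains the analysis of the Witten Laplacian. Section~\ref{sec:main} introduces the fluctuation field and proves the general theorems. Section~\ref{sec:appl} applies them. In summary, the results of this article are:
\begin{itemize}
\item a homogenisation theorem for the Witten Laplacian with sign-changing coefficients (Lemma~\ref{lem:germ} and Proposition~\ref{prop:hom});
\item the Gaussian scaling limit of the dynamic for every ergodic state, and the structure of all limit points of the stationary field (Theorems~\ref{thm:main} and~\ref{thm:dec});
\item a necessary and sufficient criterion for Mosco convergence (Theorem~\ref{thm:crit});
\item the stochastic heat equation limit for a non-perturbative class of non-convex potentials (Theorem~\ref{thm:bl} and Proposition~\ref{prop:mono});
\item a smooth, even, isotropic potential for which that limit fails (Theorem~\ref{thm:counter}).
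\end{itemize}

\section{The Witten Laplacian}\label{sec:witten}

\subsection{The linearised dynamic and positivity}

We begin with notation. The dimension $d\geq1$ is fixed. An edge is a pair $e=(x,j)$, and $\nabla\varphi(e)=\varphi(x+e_j)-\varphi(x)$. We write $V_e=V_j$. The symbols $\la\cdot,\cdot\ra$ and $|\cdot|$ refer to $\ell^2$ over sites or over edges, $\nabla^*$ is the adjoint of $\nabla$, and $-\Delta=\nabla^*\nabla$. Configurations are elements of $\Omega=\R^{\Z^d}/\R$, on which the shifts $(\tau_x\varphi)(y)=\varphi(x+y)$ act. The letter $C$ denotes constants which may change from line to line. The next condition is in force throughout.

\begin{cond}\label{cond:basic}
\begin{enumerate}
\item Each $V_j\in C^2(\R)$ is bounded from below and has a bounded second derivative, and $e^{-V_j}$ is integrable.
\item $\mu$ is a gradient Gibbs measure on $\Omega$. That is, for finite $\Lambda\subset\Z^d$, the law of $\varphi|_\Lambda$ given the heights outside $\Lambda$ has a density proportional to $\exp(-\sum_eV_e(\nabla\varphi(e)))$, the sum running over the edges which touch $\Lambda$.
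\item $\mu$ is invariant and ergodic under the shifts, and $\Ex[\nabla\varphi(e)^2]<\infty$ for all $e$.
\end{enumerate}
\end{cond}

Let $\cyl$ be the space of $C^1$ functions of finitely many gradients $\nabla\varphi(e)$ with bounded derivative. We write $\partial_x=\partial/\partial\varphi(x)$ and $DF=(\partial_xF)_{x\in\Z^d}$. For $F\in\cyl$ the vector $DF$ has finite support and sums to zero. The Gibbs property gives
\begin{equation}\label{eq:ibp}
\Ex[\partial_xF]\,=\,\Ex[F\,\partial_xH],\qquad\text{where }\partial_xH=\big(\nabla^*V'(\nabla\varphi)\big)(x),
\end{equation}
for every local $C^1$ function $F$ such that $F$ and $DF$ grow at most linearly. The gradient form is
\[
\E(F,G)\,=\,\Ex\la DF,DG\ra .
\]
Its domain $\dom(\E)$ consists of all $F\in L^2(\mu)$ whose weak derivatives satisfy $\Ex|DF|^2<\infty$. This form is closed. We denote its generator by $L$.

The drift in \eqref{eq:sde} is globally Lipschitz on $\ell^2(\Z^d,e^{-|x|})$, and this space carries $\mu$ if we normalise $\varphi(0)=0$. So \eqref{eq:sde} has a unique solution. We call its semigroup $P_t$ and always start it from $\mu$.

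Put $c(e)=V_e''(\nabla\varphi(e))$. The Hessian of $H$ is the operator $\Hs(\varphi)=\nabla^*c\,\nabla$ on $\ell^2(\Z^d)$, which is bounded uniformly in $\varphi$. On the space $\HH=L^2(\mu;\ell^2(\Z^d))$ of vector fields $v=(v_x)_x$ we define the \textbf{Witten Laplacian}
\[
W\,=\,-L+\Hs,
\]
where $L$ acts on each component. It is self-adjoint, as a bounded perturbation of $-L$, and its quadratic form is
\[
Q(v)\,=\,\sum_x\E(v_x,v_x)+\Ex\la\nabla v,c\,\nabla v\ra .
\]
The following facts are well known for convex potentials. We include the proof to show that convexity plays no role.

\begin{lem}\label{lem:dyn}
\begin{enumerate}
\item $\mu$ is reversible for \eqref{eq:sde}, $P_t=e^{tL}$, and $\cyl$ is dense in $\dom(\E)$.
\item $DP_tF=e^{-tW}DF$ for $F\in\dom(\E)$.
\item For $F\in\cyl$,
\[
F(\varphi_t)\,=\,P_tF(\varphi_0)+\sqrt2\int_0^t\big\la(e^{-(t-s)W}DF)(\varphi_s),\de B_s\big\ra .
\]
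\end{enumerate}
\end{lem}

\begin{proof}
For finite $\Lambda$ let $\varphi^\Lambda_t$ solve \eqref{eq:sde} for $x\in\Lambda$, with the other heights kept fixed. Given those heights, this is a finite-dimensional gradient diffusion with Lipschitz drift. Hence its semigroup $P^\Lambda_t$ is symmetric on $L^2(\mu)$ and belongs to the form $\sum_{x\in\Lambda}\Ex(\partial_xF)^2$ on its maximal domain. These forms increase to $\E$ as $\Lambda\uparrow\Z^d$. By the monotone convergence theorem for forms \cite{Si}, $P_t^\Lambda\to e^{tL}$ strongly. On the other hand, Gronwall's lemma gives $\varphi^\Lambda_t\to\varphi_t$ in mean square in the weighted space. So $P_t=e^{tL}$.

Let $F\in\cyl$. The derivative $J^\Lambda_{s,t}$ of $\varphi^\Lambda_t$ with respect to $\varphi^\Lambda_s$ solves $\partial_tJ=-1_\Lambda\Hs(\varphi^\Lambda_t)J$. Therefore $P^\Lambda_tF\in\cyl$ and
\begin{equation}\label{eq:fin}
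DP^\Lambda_tF(\varphi_0)\,=\,\Ex\big[(J^\Lambda_{0,t})^*DF(\varphi^\Lambda_t)\,\big|\,\varphi_0\big].
\end{equation}
We expand $J^\Lambda$ into its Dyson series. Since $V_j''$ is bounded and continuous, $(J^\Lambda_{s,t})^*DF(\varphi^\Lambda_t)$ converges in mean square to
\[
\sum_{n\geq0}(-1)^n\int_{s<s_1<\dots<s_n<t}\Hs(\varphi_{s_1})\cdots\Hs(\varphi_{s_n})\,DF(\varphi_t)\de s_1\cdots\de s_n .
\]
By the Markov property, the conditional expectation of this series given the past up to time $s$ is the Dyson series of $(e^{-(t-s)W}DF)(\varphi_s)$. Taking $s=0$, we find that $P_tF$ lies in the closure of $\cyl$ in $\dom(\E)$ and satisfies (ii). Now $P_t$ maps $L^2(\mu)$ boundedly into $\dom(\E)$, and $P_tG\to G$ in $\dom(\E)$ as $t\to0$ for $G\in\dom(\E)$. So $\cyl$ is dense, and (ii) extends to $\dom(\E)$.

The Malliavin derivative of $F(\varphi_t^\Lambda)$ at time $s$ is $\sqrt2\,1_\Lambda(J^\Lambda_{s,t})^*DF(\varphi^\Lambda_t)$. Item (iii) is the limit of the corresponding Clark--Ocone formulae.
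\end{proof}

The next lemma is Bochner's identity. It will replace ellipticity.

\begin{lem}\label{lem:pos}
$W\geq0$. Moreover, $\big(\Ex\la v,DF\ra\big)^2\leq\Var(F)\,Q(v)$ for $F\in\cyl$ and $v\in\dom(Q)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:dyn}\,(i), truncation and mollification, we may assume that $v$ has finitely many non-zero components, each of them local, smooth and bounded with bounded derivatives. Put $\delta v=\sum_x(v_x\partial_xH-\partial_xv_x)$. By \eqref{eq:ibp} we have $\Ex[\delta v]=0$ and $\Ex[F\,\delta v]=\Ex\la v,DF\ra$. The last identity also applies to $F=\delta v$. Since $\partial_y\delta v=(\Hs v)_y+\delta(\partial_yv)$, a second integration by parts gives
\[
\Ex[(\delta v)^2]\,=\,\Ex\la v,\Hs v\ra+\sum_{x,y}\Ex[\partial_xv_y\,\partial_yv_x]\,\leq\,Q(v).
\]
This proves $Q\geq0$, and the second claim follows from the Cauchy--Schwarz inequality.
\end{proof}

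\subsection{Homogenisation without ellipticity}

In this section Hilbert spaces are complexified. Let $T_jg=g\circ\tau_{e_j}$ and $c_j=c(0,j)$. The Bloch transform
\[
\hat v(\theta)\,=\,\sum_{x\in\Z^d}e^{-\ii\theta\cdot x}\,v_x\circ\tau_{-x},\qquad\theta\in[-\pi,\pi]^d,
\]
is unitary from $\HH$ onto $L^2([-\pi,\pi]^d,(2\pi)^{-d}\de\theta;L^2(\mu))$. It turns the lattice derivative in direction $j$ into $e^{\ii\theta_j}T_j-1$, and $L$ commutes with the shifts. So $W$ becomes multiplication by the family of operators
\begin{equation}\label{eq:fibre}
A(\theta)\,=\,-L+\sum_{j=1}^d(e^{\ii\theta_j}T_j-1)^*\,c_j\,(e^{\ii\theta_j}T_j-1)
\end{equation}
on $L^2(\mu)$. By Lemma~\ref{lem:pos}, $A(\theta)\geq0$ for almost every $\theta$, and by continuity for every $\theta\in\R^d$. We write $C([0,\infty])$ for the continuous functions on $[0,\infty)$ with a finite limit at infinity.

\begin{lem}\label{lem:germ}
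Let $A(\theta)$, $\theta\in\R^d$, be non-negative self-adjoint operators on a Hilbert space. Put $A_0=A(0)$ and assume that $\theta\mapsto A(\theta)-A_0$ is a smooth map into the bounded operators. Then there are bounded self-adjoint operators $\fa_{ij}$ on $\K=\ker A_0$ such that $\fa(k)=\sum_{i,j}k_ik_j\fa_{ij}$ is non-negative and
\[
\lim_{\eps\to0}\psi\big(\eps^{-2}A(\eps k)\big)\,g\,=\,\psi(\fa(k))\,g
\]
in norm, for all $k\in\R^d$, $g\in\K$ and $\psi\in C([0,\infty])$.
\end{lem}

\begin{proof}
Fix $k$ and write $A(sk)=A_0+sA_1+s^2A_2+O(|s|^3)$. The bounded operators $A_1$ and $A_2$ are linear and quadratic in $k$, respectively. Choose $M\geq\|A_1\|$ such that $\|A(sk)-A_0-sA_1\|\leq Ms^2$ for $|s|\leq1$. For $w\in\dom(A_0^{1/2})$ we then have
\[
\|A_0^{1/2}w\|^2+s\,\la A_1w,w\ra+Ms^2\|w\|^2\,\geq\,0\qquad\text{for all }s\in\R .
\]
For $|s|\leq1$ this holds because $A(sk)\geq0$, and for $|s|\geq1$ because $M\geq\|A_1\|$. Hence
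\begin{equation}\label{eq:rel}
|\la A_1w,w\ra|\,\leq\,2\sqrt M\,\|w\|\,\|A_0^{1/2}w\| .
\end{equation}
In particular $\la A_1g,g\ra=0$ for $g\in\K$. Apply \eqref{eq:rel} to $tg+w$, divide by $t$, let $t\to\infty$, and rotate the phase of $w$. This gives $|\la A_1g,w\ra|\leq\sqrt M\|g\|\,\|A_0^{1/2}w\|$. The range of $A_0^{1/2}$ is dense in $\K^\perp$. So there is a unique bounded operator $R=R(k):\K\to\K^\perp$, linear in $k$, with
\begin{equation}\label{eq:R}
\la A_1g,w\ra\,=\,\la Rg,A_0^{1/2}w\ra,\qquad g\in\K,\ w\in\dom(A_0^{1/2}).
\end{equation}
With $P$ the orthogonal projection onto $\K$, we define
\begin{equation}\label{eq:germ}
\fa(k)\,=\,PA_2|_{\K}-R^*R .
\end{equation}

Let $\lambda>0$, $g\in\K$, $w_\eps=(\lambda+\eps^{-2}A(\eps k))^{-1}g$ and $z_\eps=\eps^{-1}A_0^{1/2}w_\eps$. Then $\|w_\eps\|\leq\|g\|/\lambda$, and by \eqref{eq:rel}, for $\eps\leq1$,
\[
\|g\|^2/\lambda\,\geq\,\eps^{-2}\la A(\eps k)w_\eps,w_\eps\ra\,\geq\,\|z_\eps\|^2-2\sqrt M\|w_\eps\|\|z_\eps\|-M\|w_\eps\|^2 .
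\]
So $z_\eps$ is bounded. Let $(w,z)$ be a weak accumulation point of $(w_\eps,z_\eps)$. Then $w\in\K$ and $z\in\K^\perp$. The resolvent equation, tested with $\chi\in\dom(A_0^{1/2})$, reads
\[
\lambda\la w_\eps,\chi\ra+\eps^{-1}\big(\la z_\eps,A_0^{1/2}\chi\ra+\la w_\eps,A_1\chi\ra\big)+\la w_\eps,A_2\chi\ra\,=\,\la g,\chi\ra+O(\eps).
\]
Multiplying by $\eps$ and using \eqref{eq:R}, we obtain $z=-Rw$. If $\chi\in\K$, the bracket equals $\eps\la z_\eps,R\chi\ra$ by \eqref{eq:R}, and in the limit we obtain $(\lambda+\fa(k))w=g$. Thus the self-adjoint operator $\lambda+\fa(k)$ is onto, and hence invertible, for every $\lambda>0$. It follows that $\fa(k)\geq0$ and that $w_\eps$ converges weakly to $(\lambda+\fa(k))^{-1}g$.

The function $\lambda\mapsto\la w_\eps,g\ra$ is convex with derivative $-\|w_\eps\|^2$. Its pointwise limit is differentiable, so the derivatives converge as well. Hence $w_\eps$ converges in norm. As the limit lies in $\K$, we can iterate and obtain the claim for $\psi(\lambda)=(1+\lambda)^{-n}$, $n\geq0$. These functions span a dense subspace of $C([0,\infty])$.
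\end{proof}

From now on $\K$ and $\fa(k)$ refer to the family \eqref{eq:fibre}. Clearly $1\in\K$. Let $\varrho_k$ be the spectral measure of $\fa(k)$ with respect to the unit vector $1$. It is a probability measure on $[0,C|k|^2]$, it depends continuously on $k$, and $\varrho_{-k}=\varrho_k$. Its mean defines a non-negative symmetric matrix $\bar a$ through
\[
k\cdot\bar ak\,=\,\la\fa(k)1,1\ra\,=\,\int\lambda\de\varrho_k(\lambda).
\]
Item (i) below says that $\bar a$ is given by the same formula as in the convex case \cite{GOS}. Item (ii) bounds it from below by what physicists call the helicity modulus \cite{FBJ}.

\begin{prop}\label{prop:hom}
\begin{enumerate}
\item For $k\in\R^d$,
\begin{equation}\label{eq:var}
k\cdot\bar ak\,=\,\inf_{\chi\in\dom(\E)}I(k,\chi),\qquad I(k,\chi)=\E(\chi,\chi)+\sum_{j=1}^d\Ex\big[c_j\,(k_j+T_j\chi-\chi)^2\big],
\end{equation}
where $\chi$ is real-valued.
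\item Let $K\in C_c^\infty(\R^d;\R^d)$. Let $K^\eps$ be functions on the edges, supported in a ball of radius $O(1/\eps)$, with $K^\eps(x,j)=\eps^{d/2}(K_j(\eps x)+O(\eps))$ uniformly. Then
\[
\int_{\R^d}K\cdot\bar aK\de x\,\geq\,\limsup_{\eps\to0}\Big(\Ex\la K^\eps,c\,K^\eps\ra-\Var\la K^\eps,V'(\nabla\varphi)\ra\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Expanding \eqref{eq:fibre} gives $\la A_21,1\ra=\sum_jk_j^2\,\Ex c_j$ and, for real $\chi$, $\la A_11,\chi\ra=\ii\sum_jk_j\Ex[c_j(T_j\chi-\chi)]$. So $R(k)1=\ii r(k)$ with a real function $r(k)\in\K^\perp$ which is linear in $k$. By \eqref{eq:R} and \eqref{eq:germ},
\[
I(k,\chi)\,=\,k\cdot\bar ak+\|A_0^{1/2}\chi+r(k)\|^2 .
\]
This proves (i). It also shows that for $\delta>0$ there are $\chi_1,\dots,\chi_d\in\dom(\E)$ with $I(k,\sum_jk_j\chi_j)\leq k\cdot\bar ak+\delta|k|^2$ for all $k$.

For (ii), let $F=\la K^\eps,V'(\nabla\varphi)\ra\in\cyl$, so that $DF=\nabla^*(cK^\eps)$. Lemma~\ref{lem:pos} gives $Q(v)+2\Ex\la\nabla v,cK^\eps\ra+\Var F\geq0$ for $v\in\dom(Q)$. Equivalently,
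\[
\sum_x\E(v_x,v_x)+\Ex\big\la K^\eps+\nabla v,c\,(K^\eps+\nabla v)\big\ra\,\geq\,\Ex\la K^\eps,cK^\eps\ra-\Var F .
\]
Choose $v_x=\sum_jK^\eps(x,j)\,\chi_j\circ\tau_x$. The terms of $\nabla v$ in which the derivative falls on $K^\eps$ have norm $O(\eps)$. By shift invariance the left-hand side therefore converges to $\int I(K,\sum_jK_j\chi_j)\de x$. Now let $\delta\to0$.
\end{proof}

\begin{rem}
If $c_j>0$ almost surely for all $j$, then every element of $\K$ is shift invariant and hence constant. In that case $\varrho_k$ is the Dirac mass at $k\cdot\bar ak$. If $c_j$ changes sign, the two terms in \eqref{eq:fibre} can cancel and this argument is lost.
\end{rem}

\section{Preliminaries on the fluctuation field and main results}\label{sec:main}

\subsection{Basic terminology and two-scale convergence}\label{sec:term}

For $f\in L^2(\R^d)$ let $\hat f(k)=\int e^{-\ii k\cdot x}f(x)\de x$ and
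\[
f^\eps(x)\,=\,\eps^{-d/2}\int_{\eps x+[0,\eps)^d}f(y)\de y,\qquad x\in\Z^d .
\]
Then $|f^\eps|\leq\|f\|_{L^2}$. We regard $f^\eps$ also as a deterministic element of $\HH$. The space of test functions is $\T=\{f\in C_c^\infty(\R^d;\R):\int f\de x=0\}$. For $f\in\T$ the function
\[
F^\eps_f\,=\,\eps\la\varphi,f^\eps\ra-\Ex\big[\eps\la\varphi,f^\eps\ra\big]
\]
belongs to $\cyl$, and $DF^\eps_f=\eps f^\eps$. The \textbf{fluctuation field} and its increments are
\[
\Phi^\eps_t(f)=F^\eps_f(\varphi_{t/\eps^2}),\qquad X^\eps_t(f)=\Phi^\eps_t(f)-\Phi^\eps_0(f).
\]
We abbreviate $P^\eps_t=P_{t/\eps^2}$ and $W^\eps=\eps^{-2}W$, and we put
\[
[f,g]_\psi\,=\,\int_{\R^d}\hat f(k)\overline{\hat g(k)}\int\psi(\lambda)\de\varrho_k(\lambda)\dk,\qquad\psi_t(\lambda)=\int_0^te^{-s\lambda}\de s .
\]
For $v\in\HH$ let $Z_\eps v(k)=\eps^{d/2}\hat v(\eps k)$ if $\eps k\in[-\pi,\pi]^d$, and $Z_\eps v(k)=0$ otherwise. The map $Z_\eps$ is an isometry from $\HH$ into $L^2(\R^d,(2\pi)^{-d}\de k;L^2(\mu))$.

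\begin{lem}\label{lem:two}
Let $f,g\in\T$ and let $\psi,\tilde\psi\in C([0,\infty])$ be real-valued.
\begin{enumerate}
\item $Z_\eps\,\psi(W^\eps)f^\eps$ converges in norm to $k\mapsto\hat f(k)\,\psi(\fa(k))1$.
\item The random variable $\la\psi(W^\eps)f^\eps,\tilde\psi(W^\eps)g^\eps\ra$ converges in $L^1(\mu)$ to the constant $[f,g]_{\psi\tilde\psi}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $h\in C_c(\R^d)$ and $u\in L^\infty(\mu)$ consider the elementary field $v^\eps_x=h^\eps(x)\,u\circ\tau_x$. Then $Z_\eps v^\eps\to\hat h\,u$ pointwise, and the norms do not exceed that of the limit. So the convergence holds in norm. In particular $Z_\eps f^\eps\to\hat f\,1$. Since $Z_\eps\psi(W^\eps)f^\eps(k)=\psi(\eps^{-2}A(\eps k))Z_\eps f^\eps(k)$, Item (i) follows from Lemma~\ref{lem:germ} and dominated convergence.

For (ii) we show more generally that, if $Z_\eps v^\eps$ and $Z_\eps w^\eps$ converge in norm, then $\la v^\eps,w^\eps\ra$ converges in $L^1(\mu)$ to the scalar product of the two limits. The pairing is bounded from $\HH\times\HH$ to $L^1(\mu)$, and the functions $\hat h\,u$ span a dense subspace. So it suffices to treat two elementary fields. For these the claim is the mean ergodic theorem with a continuous, compactly supported weight.
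\end{proof}

Lemmas~\ref{lem:dyn}\,(ii) and~\ref{lem:two} give
\begin{equation}\label{eq:cov}
\Ex\big[F^\eps_g\,(F^\eps_f-P^\eps_tF^\eps_f)\big]\,=\,\Ex\la g^\eps,\psi_t(W^\eps)f^\eps\ra\,\longrightarrow\,[f,g]_{\psi_t}.
\end{equation}
As $P_t$ is a non-negative operator, we may let $t\to\infty$ and apply Jensen's inequality. With $1/0=\infty$, this yields
\begin{equation}\label{eq:lower}
\liminf_{\eps\to0}\Var F^\eps_f\,\geq\,[f,f]_{1/\lambda}\,\geq\,\int_{\R^d}\frac{|\hat f(k)|^2}{k\cdot\bar ak}\dk .
\end{equation}

We shall use the following \textbf{localisation} argument. Let $\Theta$ be even and continuous on $\R^d\setminus\{0\}$ with $|\Theta(k)|\leq C(|k|^{-2}+|k|^2)$. If $\int|\hat f|^2\Theta\de k\geq0$ for all $f\in\T$, then $\Theta\geq0$. To see this, take for $f$ the Laplacian of $h(\delta x)\cos(k_0\cdot x)$ with $h\in C_c^\infty(\R^d)$, and let $\delta\to0$.

For a positive definite matrix $a$, the stationary solution of \eqref{eq:she} is the centred Gaussian process with covariance
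\[
\Ex[\Phi_t(f)\Phi_s(g)]\,=\,\int_{\R^d}\hat f(k)\overline{\hat g(k)}\,\frac{e^{-|t-s|\,k\cdot ak}}{k\cdot ak}\dk .
\]
Its marginal $\gamma_a$ is a Gaussian free field. Its Dirichlet form $\E^a$ is the closure of the $L^2(\R^d)$-gradient form on cylindrical functions in $L^2(\gamma_a)$.

\begin{rem}\label{rem:mosco}
Suppose that $\Phi^\eps_0$ converges in law to $\gamma_a$. Substituting $\Phi_0^\eps$ into bounded, continuous cylindrical functions makes the spaces $L^2(\mu)$, indexed by $\eps$, converge to $L^2(\gamma_a)$ in the sense of \cite{KS}. By \cite[Theorem 2.4]{KS}, Mosco convergence of $\eps^{-2}\E$ to $\E^a$ is equivalent to strong convergence of the semigroups. The latter implies that the finite-dimensional distributions of $\Phi^\eps$ converge to those of the stationary solution of \eqref{eq:she}. Conversely, convergence of the two-time distributions gives weak convergence of the semigroups. It is strong because $\|P_tF\|^2=\Ex[F\,P_{2t}F]$.
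\end{rem}

\subsection{The scaling limit}

The first theorem needs nothing beyond Condition~\ref{cond:basic}.

\begin{thm}\label{thm:main}
For $f_1,\dots,f_m\in\T$ the process $(X^\eps(f_1),\dots,X^\eps(f_m))$ converges in law in $C([0,\infty);\R^m)$ as $\eps\to0$. The limit $X$ is the centred Gaussian process with
\begin{equation}\label{eq:limcov}
\Ex[X_t(f)X_s(g)]\,=\,\int_{\R^d}\hat f(k)\overline{\hat g(k)}\int\frac{1-e^{-t\lambda}-e^{-s\lambda}+e^{-|t-s|\lambda}}{\lambda}\de\varrho_k(\lambda)\dk .
\end{equation}
At $\lambda=0$ the inner integrand is read as its limit $2\min(t,s)$.
\end{thm}

In Fourier variables, \eqref{eq:system} is an Ornstein--Uhlenbeck equation with drift $-\fa(k)$. So \eqref{eq:limcov} is the covariance of the equilibrium increments of $\la U_t,1\ra_\K$. This is the meaning we give to \eqref{eq:system}.

\begin{proof}
We start with tightness, by the time reversal argument of Lyons and Zheng \cite{LZ}. By \eqref{eq:sde} we have $X^\eps_t(f)-X^\eps_s(f)=N+S$, where $N$ is centred Gaussian with variance $2|t-s|\,|f^\eps|^2$ and $S$ is the time integral of a function of the configuration. Reversal of time on $[s,t]$ changes the sign of the increment and preserves $S$. So $-(N+S)-S$ has the same law as $N$. The increment is half the difference of these two variables, and hence
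\begin{equation}\label{eq:four}
\Ex\big|X^\eps_t(f)-X^\eps_s(f)\big|^4\,\leq\,12\,|t-s|^2\,\|f\|_{L^2}^4 .
\end{equation}
Kolmogorov's criterion gives tightness. By \eqref{eq:cov} and reversibility, the covariances converge to $[f,g]_{\psi_t+\psi_s-\psi_{|t-s|}}$, which is \eqref{eq:limcov}.

Let $Y^\eps=\sum_lX^\eps_{t_l}(f_l)$ be a finite sum with arbitrary $f_l\in\T$, and let $g\in\T$. The limits $\sigma^2=\lim\Ex[(Y^\eps)^2]$ and $\gamma=\lim\Ex[Y^\eps\Phi_0^\eps(g)]$ exist by \eqref{eq:cov}. We claim that
\begin{equation}\label{eq:char}
\Ex\,e^{\ii(Y^\eps+\Phi^\eps_0(g))}-e^{-\sigma^2/2-\gamma}\,\Ex\,e^{\ii\Phi^\eps_0(g)}\,\longrightarrow\,0 .
\end{equation}
The case $g=0$ completes the proof. The general case is needed for the next theorem.

By Lemma~\ref{lem:dyn}\,(iii), $Y^\eps=M^\eps+G^\eps(\varphi_0)$. Here $G^\eps=\sum_l(P^\eps_{t_l}-1)F^\eps_{f_l}$, and $M^\eps$ is the terminal value of a continuous martingale with total quadratic variation
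\[
2\int_0^\infty\Big|\sum_{l:\,t_l>s}e^{-(t_l-s)W^\eps}f_l^\eps\Big|^2(\varphi_{s/\eps^2})\de s .
\]
By Lemma~\ref{lem:two}\,(ii), stationarity and dominated convergence, this converges in $L^1$ to a constant $\sigma_M^2$. Stop the martingale when its quadratic variation reaches $\sigma_M^2+1$, which happens with vanishing probability. The exponential martingale $\exp(\ii M+\frac12\la M\ra)$ is then bounded, and we obtain
\begin{equation}\label{eq:mart}
\Ex\big[e^{\ii M^\eps}\,\big|\,\varphi_0\big]\,\longrightarrow\,e^{-\sigma_M^2/2}\quad\text{in }L^1 .
\end{equation}

Next, $G^\eps=\eps^{-2}LU^\eps$ with $U^\eps=\sum_l\int_0^{t_l}P^\eps_sF^\eps_{f_l}\de s$. By Lemma~\ref{lem:dyn}\,(ii),
\[
DU^\eps=\eps\sum_l\psi_{t_l}(W^\eps)f^\eps_l,\qquad DG^\eps=\eps\sum_l(e^{-t_lW^\eps}-1)f_l^\eps .
\]
So Lemma~\ref{lem:two}\,(ii) shows that $-\eps^{-2}\la DU^\eps,DG^\eps\ra$ and $-\eps^{-2}\la DU^\eps,DF^\eps_g\ra$ converge in $L^1(\mu)$ to constants. Their expectations are $\Ex[(G^\eps)^2]$ and $\Ex[G^\eps F^\eps_g]$. Since $M^\eps$ is orthogonal to all functions of $\varphi_0$, the constants are $\sigma_G^2=\sigma^2-\sigma_M^2$ and $\gamma$. Put $u_\eps(\zeta)=\Ex\exp(\ii(\zeta G^\eps+F^\eps_g))$. The chain rule for $\E$ gives
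\[
u_\eps'(\zeta)\,=\,\eps^{-2}\,\Ex\Big[\big\la DU^\eps,\zeta DG^\eps+DF^\eps_g\big\ra\,e^{\ii(\zeta G^\eps+F^\eps_g)}\Big]\,=\,-(\zeta\sigma_G^2+\gamma)\,u_\eps(\zeta)+o(1),
\]
uniformly in $\zeta\in[0,1]$. Hence $u_\eps(1)=e^{-\sigma_G^2/2-\gamma}u_\eps(0)+o(1)$. Together with \eqref{eq:mart} this is \eqref{eq:char}.
\end{proof}

The increments determine the field up to a part which does not depend on time. The next theorem shows that this part decouples.

\begin{thm}\label{thm:dec}
Let $\T_0\subset\T$ be a finite-dimensional subspace, and assume that $\limsup_{\eps\to0}\Var F^\eps_f<\infty$ for $f\in\T_0$. Then $(\Phi^\eps_t(f))_{t\geq0,f\in\T_0}$ is tight as $\eps\to0$, and every limit point has the form
\[
\Phi_t\,=\,\Gamma_t+\Psi .
\]
Here $\Gamma$ is the centred stationary Gaussian process with
\[
\Ex[\Gamma_t(f)\Gamma_s(g)]\,=\,[f,g]_{e^{-|t-s|\lambda}/\lambda},
\]
and $\Psi$ is centred, constant in time and independent of $\Gamma$.
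\end{thm}

\begin{proof}
Tightness follows from \eqref{eq:four}. Let $\Phi$ be a limit point. Its increments $X$ are described by Theorem~\ref{thm:main}. By \eqref{eq:lower} we have $[f,f]_{1/\lambda}<\infty$, so a process $\Gamma$ with the stated covariance exists. Its increments have the law of $X$, and its covariance tends to zero as $|t-s|\to\infty$. Hence $\Gamma_0=-\lim_nn^{-1}\sum_{j=1}^n(\Gamma_j-\Gamma_0)$ in $L^2$. We may therefore realise $\Gamma$ on the probability space of $\Phi$ by
\[
\Gamma_0=-\lim_{n\to\infty}\frac1n\sum_{j=1}^nX_j,\qquad\Gamma_t=\Gamma_0+X_t,
\]
and we put $\Psi=\Phi_0-\Gamma_0$. Let $\mathcal G$ be the closed linear span of the variables $X_t(f)$. It contains all $\Gamma_t(f)$.

The products $X^\eps_t(f)\Phi^\eps_0(g)$ are uniformly integrable by \eqref{eq:four}. So \eqref{eq:cov} gives $\Ex[X_t(f)\Phi_0(g)]=-[f,g]_{\psi_t}=\Ex[X_t(f)\Gamma_0(g)]$. Thus $\Psi(g)$ is orthogonal to $\mathcal G$. By \eqref{eq:char} and continuity,
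\[
\Ex\,e^{\ii(Y+\Phi_0(g))}\,=\,\exp\big(-\tfrac12\Ex[Y^2]-\Ex[Y\Gamma_0(g)]\big)\,\Ex\,e^{\ii\Phi_0(g)},\qquad Y\in\mathcal G .
\]
Replacing $Y$ by $Y-\Gamma_0(g)$, we find that $\Ex\,e^{\ii(Y+\Psi(g))}$ is the product of $e^{-\Ex[Y^2]/2}$ and a factor which does not depend on $Y$. So $\Psi$ is independent of $\mathcal G$.
\end{proof}

We can now say exactly when the limit is the scalar equation.

\begin{thm}\label{thm:crit}
\begin{enumerate}
\item If, along some sequence $\eps\to0$, the finite-dimensional distributions of $\Phi^\eps$ converge to those of the stationary solution of \eqref{eq:she}, then $a=\bar a$.
\item The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\bar a$ is positive definite and, for all $f\in\T$,
\[
\limsup_{\eps\to0}\Var F^\eps_f\,\leq\,\int_{\R^d}\frac{|\hat f(k)|^2}{k\cdot\bar ak}\dk .
\]
\item For some positive definite $a$, the process $\Phi^\eps$ converges in law to the stationary solution of \eqref{eq:she}, together with its second moments.
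\item For some positive definite $a$, the field $\Phi^\eps_0$ converges in law to $\gamma_a$, together with its second moments, and $\eps^{-2}\E$ converges to $\E^a$ in the sense of Mosco.
\end{enumerate}
\end{enumerate}
Convergence in law in {\rm(b)} refers to $C([0,\infty);\R^m)$ for any $m$ test functions.
\end{thm}

\begin{proof}
Under the assumption of (i), Theorem~\ref{thm:main} gives
\[
[f,f]_{\psi_t}\,=\,\int_{\R^d}|\hat f(k)|^2\,\psi_t(k\cdot ak)\dk,\qquad t\geq0 .
\]
We have $\psi_t(\lambda)=t-t^2\lambda/2+O(t^3\lambda^2)$, and $\varrho_k$ is supported in $[0,C|k|^2]$. Comparing the coefficients of $t^2$ and localising, we get $a=\bar a$.

In (ii), (b) implies (a) by (i). The equivalence of (b) and (c) is Remark~\ref{rem:mosco}, combined with \eqref{eq:four} and \eqref{eq:cov}. Assume (a). Then the variances converge and equality holds throughout \eqref{eq:lower}. Equality in Jensen's inequality forces $\varrho_k$ to be the Dirac mass at $k\cdot\bar ak$ for almost every $k$. So the process $\Gamma$ of Theorem~\ref{thm:dec} is the stationary solution of \eqref{eq:she} with $a=\bar a$. For every limit point, Fatou's lemma gives $\Var\Psi(f)\leq\lim_\eps\Var F^\eps_f-[f,f]_{1/\lambda}=0$. This proves (b).
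\end{proof}

\section{Application to non-convex potentials and a counterexample}\label{sec:appl}

\subsection{A Brascamp--Lieb inequality for odd functions}

The criterion of Theorem~\ref{thm:crit} asks for a variance bound with the exact constant. We now show that a variance bound with any constant suffices, provided that it also holds for non-linear functions. For $r:\Z^d\to\R$ with $\sum_xr_x=0$ we write $|r|_{-1}^2=\la r,(-\Delta)^{-1}r\ra$. For $f\in\T$ we write $\|f\|_{-1}^2=(2\pi)^{-d}\int|\hat f|^2|k|^{-2}\de k$.

\begin{cond}\label{cond:bl}
There is $\alpha>0$ such that
\begin{equation}\label{eq:bl}
\Var F\,\leq\,\alpha^{-1}\,\Ex|DF|_{-1}^2 .
\end{equation}
This is required either for all $F\in\cyl$, or only for all odd $F\in\cyl$ in case the $V_j$ are even and $\mu$ is invariant under $\varphi\mapsto-\varphi$.
\end{cond}

\begin{thm}\label{thm:bl}
Under Condition~\ref{cond:bl} we have $\bar a\geq\alpha$, and the three statements of Theorem~\ref{thm:crit}\,(ii) hold. In particular, $\Phi^\eps$ converges to the stationary solution of \eqref{eq:she} with $a=\bar a$.
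\end{thm}

\begin{proof}
Let $f\in\T$ and let $\psi$ be a real linear combination of functions $\lambda\mapsto e^{-t\lambda}$, $t\geq0$. Put $G^\eps=\psi(-\eps^{-2}L)F^\eps_f$ and $r^\eps=\psi(W^\eps)f^\eps$, so that $DG^\eps=\eps r^\eps$. The main step is to prove
\begin{equation}\label{eq:key}
\limsup_{\eps\to0}\Var G^\eps\,\leq\,\frac1\alpha\int_{\R^d}\frac{|\hat f(k)|^2}{|k|^2}\Big(\int\psi\de\varrho_k\Big)^2\dk .
\end{equation}

First we check that \eqref{eq:bl} applies to $G^\eps$, for fixed $\eps$. The functions $P^\Lambda_tF^\eps_f$ from the proof of Lemma~\ref{lem:dyn} belong to $\cyl$, and they are odd in the symmetric case. Since $\Hs$ has finite range, \eqref{eq:fin} bounds $|e^{|x|}DP^\Lambda_tF^\eps_f|$ uniformly in $\Lambda$ and $\varphi$. So the convergence of $DP^\Lambda_tF^\eps_f$ in $\HH$ also holds with the weight $e^{|x|/2}$. For $r$ with zero sum we have $|r|_{-1}\leq C\sum_x|x||r_x|$. Hence $\sum_xr^\eps_x=0$ almost surely, and
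\[
\Var G^\eps\,\leq\,\alpha^{-1}\,\Ex\la r^\eps,(-\eps^{-2}\Delta)^{-1}r^\eps\ra .
\]

Next we show that $r^\eps$ lives on the scale $1/\eps$, by the method of Davies \cite{Da}. Let $\omega(x)=\eps\min(|x|,n)$ and $\eps\leq1$. The multiplication operator $e^\omega$ commutes with $L$. The symmetric part of $e^\omega\Hs e^{-\omega}-\Hs$ vanishes on the diagonal and has the entries $-c(e)(\cosh\nabla\omega(e)-1)$ on the edges. So its norm is at most $C\eps^2$. Since $W\geq0$, it follows that $\|e^\omega e^{-tW^\eps}e^{-\omega}\|\leq e^{Ct}$. Letting $n\to\infty$, we obtain $\Ex|e^{\eps|x|}r^\eps|^2\leq C$ uniformly in $\eps$.

Put $\check r(p)=\eps^{d/2}\sum_xe^{-\ii\eps p\cdot x}r^\eps_x$ for $p\in[-\pi/\eps,\pi/\eps]^d$. The weighted bound and $\check r(0)=0$ give $\Ex|\check r(p)|^2\leq C|p|^2$. Moreover $\int\Ex|\check r(p)|^2\de p\leq C$, and the symbol of $-\eps^{-2}\Delta$ is at least $|p|^2/C$. Splitting the integral over $p$ at $|p|=\rho$, we get for $\delta,\rho>0$
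\[
\Ex\la r^\eps,(-\eps^{-2}\Delta)^{-1}r^\eps\ra\,\leq\,\Ex\la r^\eps,(\delta-\eps^{-2}\Delta)^{-1}r^\eps\ra+C\rho^d+C\delta\rho^{-4}.
\]
Under $Z_\eps$ the operator $(\delta-\eps^{-2}\Delta)^{-1}$ becomes multiplication by
\[
\Big(\delta+\eps^{-2}\sum_j(e^{\ii\eps k_j}T_j-1)^*(e^{\ii\eps k_j}T_j-1)\Big)^{-1}.
\]
By the spectral theorem for the commuting unitaries $T_j$ and by ergodicity, this converges strongly to $(\delta+|k|^2)^{-1}$ times the projection onto the constants. We apply Lemma~\ref{lem:two}\,(i) and note that $\Ex[\psi(\fa(k))1]=\int\psi\de\varrho_k$. Letting $\eps\to0$, then $\delta\to0$ and then $\rho\to0$ proves \eqref{eq:key}.

As in \eqref{eq:cov}, $\Var G^\eps\geq\Ex[G^\eps(G^\eps-P^\eps_tG^\eps)]\to[f,f]_{\psi^2\psi_t}$. So \eqref{eq:key} and localisation yield
\[
\int\psi^2\psi_t\de\varrho_k\,\leq\,\frac1{\alpha|k|^2}\Big(\int\psi\de\varrho_k\Big)^2,\qquad k\neq0,\ t>0 .
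\]
For given $k$ choose $\psi(\lambda)=e^{-\lambda}-\int e^{-\lambda'}\de\varrho_k(\lambda')$. The right-hand side vanishes, so $\varrho_k$ is a Dirac mass, necessarily at $k\cdot\bar ak$. The choice $\psi=1$ with $t\to\infty$ gives $k\cdot\bar ak\geq\alpha|k|^2$. Finally,
\[
\Var F^\eps_f\,=\,\Ex\big[F^\eps_f(F^\eps_f-P^\eps_{2t}F^\eps_f)\big]+\Var P^\eps_tF^\eps_f .
\]
We apply \eqref{eq:cov} to the first term and \eqref{eq:key} with $\psi(\lambda)=e^{-t\lambda}$ to the second. Letting $t\to\infty$ gives statement (a) of Theorem~\ref{thm:crit}\,(ii).
\end{proof}

The next proposition provides states which satisfy Condition~\ref{cond:bl}. Representing the measure as a mixture of log-concave ones is an idea from \cite{BK,BS,BCS}. For odd functions the simplest such representation is enough.

\begin{prop}\label{prop:mono}
Let $V_j\in C^2(\R)$ be even with bounded second derivative and $V_j'(s)\geq\alpha s$ for $s\geq0$, where $\alpha>0$. The Gibbs measures $\mu_N$ on $\R^{(\Z/N\Z)^d}/\R$ are tight. Almost every ergodic component of every limit point satisfies Conditions~\ref{cond:basic} and~\ref{cond:bl}.
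\end{prop}

\begin{proof}
The function $V_j(s)-\alpha s^2/2$ is non-decreasing in $|s|$. So
\[
e^{-V_j(s)}\,=\,e^{-\alpha s^2/2}\int1_{\{|s|<r\}}\de\pi_j(r)
\]
for a finite measure $\pi_j$ on $(0,\infty]$. Thus $\mu_N$ is a mixture of measures, each of which is the Gaussian with weight $e^{-\alpha|\nabla\varphi|^2/2}$ conditioned on a symmetric convex set. An odd function has mean zero under each of them. The Brascamp--Lieb inequality \cite{BL} therefore gives $\Ex F^2\leq\alpha^{-1}\Ex|DF|^2_{-1}$ under $\mu_N$, with the Laplacian of the torus. In particular $\Ex[\nabla\varphi(e)^2]\leq1/\alpha$, which implies tightness. On vectors with zero sum and a fixed finite support, the Green function of the torus converges to that of $\Z^d$. So every limit point $\bar\mu$ is a symmetric, shift invariant gradient Gibbs measure which satisfies \eqref{eq:bl} for odd $F\in\cyl$. Its ergodic components are Gibbs measures, and almost all of them have finite second moments.

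Let $\mathcal I$ be the invariant $\sigma$-algebra. For bounded $u\in\cyl$ let $\bar u_n$ be the average of the shifts of $u$ over a box of side $n$. Then $\bar u_n\to\Ex[u|\mathcal I]$ in $L^2(\bar\mu)$. Since $|\nabla^*\eta|_{-1}\leq|\eta|$ for functions $\eta$ on the edges, we have $|D\bar u_n|_{-1}\leq Cn^{-d/2}$. If $u$ is odd, \eqref{eq:bl} gives $\Ex[u|\mathcal I]=0$. So almost every component is symmetric, and $\mathcal I$ is generated, up to null sets, by the variables $\Ex[u|\mathcal I]$ with even $u$.

Let $F\in\cyl$ be odd and bounded, let $u^1,\dots,u^m\in\cyl$ be even and bounded, and let $h$ be smooth and bounded with bounded derivative. We apply \eqref{eq:bl} to $F\,h(\bar u^1_n,\dots,\bar u^m_n)$ and let $n\to\infty$. This gives $\Ex[F^2G^2]\leq\alpha^{-1}\Ex[|DF|^2_{-1}G^2]$ with $G=h(\Ex[u^1|\mathcal I],\dots,\Ex[u^m|\mathcal I])$. Hence \eqref{eq:bl} holds for $F$ under almost every component. We conclude by using a countable family of such $F$ which approximates every odd element of $\cyl$, locally uniformly in $C^1$ and with bounded derivatives.
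\end{proof}

The class is invariant under multiplication of $V_j$ by a positive constant, so all temperatures are covered. It contains the mixtures of Gaussians for which \cite{BK} proves phase coexistence.

\subsection{A periodic perturbation of the quadratic potential: failure of the stochastic heat equation}

Let $d=2$ and let $V_1=V_2=V$ be the potential \eqref{eq:pot}. Completing the square in $n$ shows that $V(s)-\frac{\beta\kappa}{2(\beta+\kappa)}s^2$ is smooth, even and periodic. So Condition~\ref{cond:basic}\,(i) holds.

We need some inequalities for lattice Gaussians. They are due to Regev and Stephens-Davidowitz \cite{RS}, and the short proof below is Ginibre's doubling argument \cite{Gi}.

\begin{lem}\label{lem:lat}
Let $\mathbb G=\R^l\times\Z^m$ carry the probability measure with density proportional to $e^{-q/2}$, where $q$ is a positive definite quadratic form on $\R^{l+m}$. Let $X,Y$ be linear functionals.
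\begin{enumerate}
\item $\Cov(\cos X,\cos Y)\geq0$.
\item $\Ex\cos X$ does not decrease, and $\Var X$ does not increase, if some real coordinates are conditioned to vanish or if the integer coordinates are restricted to a linear subspace.
\item If $X^2\leq s^2q$ on $\R^{l+m}$, then $\Ex e^{tX}\leq e^{s^2t^2/2}$ for $t\in\R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x,x'$ be independent samples, $u=x+x'$ and $v=x-x'$. Since $q(x)+q(x')=(q(u)+q(v))/2$, the variables $u$ and $v$ are independent and identically distributed given their common class in $\mathbb G/2\mathbb G$. With $h=\sin(X/2)\sin(Y/2)$ we get $\Cov(\cos X,\cos Y)=2\,\Ex[h(u)h(v)]\geq0$. This is (i).

Expanding (i) for small $Y$ gives $\Cov(\cos X,Y^2)\leq0$. So $\Ex\cos X$ is non-decreasing in $t$ when $q$ is replaced by $q+tY^2$. The operations in (ii) arise from finitely many such steps with $t\to\infty$. The claim on the variance follows by expanding for small $X$.

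For (iii), complete the square. By Poisson summation, the integral over $\mathbb G$ of a shifted Gaussian is at most that of the centred one.
\end{proof}

For finite $\Lambda\subset\Z^2$ let $E(\Lambda)$ be the set of edges touching $\Lambda$. Consider pairs $(\varphi,n)\in\R^\Lambda\times\Z^{E(\Lambda)}$, extended by zero, with
\[
q(\varphi,n)\,=\,\beta|\nabla\varphi-n|^2+\kappa|n|^2\,\geq\,(\beta^{-1}+\kappa^{-1})^{-1}|\nabla\varphi|^2 .
\]
The marginal law $\mu_\Lambda$ of $\varphi$ is the Gibbs measure for $V$ with zero boundary values. We also need the discrete Gaussian model $\nu_{\Lambda,\kappa}$, which is the measure on $m\in\Z^\Lambda$ with $q(m)=\kappa|\nabla m|^2$.

\begin{lem}\label{lem:state}
As $\Lambda\uparrow\Z^2$, the laws of the gradients under $\mu_\Lambda$ and $\nu_{\Lambda,\kappa}$ converge, together with all moments. The limits $\mu$ and $\nu_\kappa$ are mixing gradient Gibbs measures with zero tilt, invariant under all symmetries of $\Z^2$.
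\end{lem}

\begin{proof}
Let $X,Y$ be linear functionals of finitely many gradients. By Lemma~\ref{lem:lat}, $\Ex_\Lambda\cos X$ is non-increasing in $\Lambda$, and the exponential moments of $X$ are bounded uniformly. All measures are symmetric. So the limit exists and does not depend on the exhaustion, which gives the invariance. It is Gibbs because the conditional laws in finite sets depend continuously on finitely many heights.

For fixed $\Lambda$ and large $|x|$, the measure on $\Lambda\cup(\Lambda+x)$ is a product. Hence, for either sign,
\[
\limsup_{|x|\to\infty}\Ex\cos(X\pm Y\circ\tau_x)\,\leq\,\inf_\Lambda\Ex_\Lambda\cos X\,\Ex_\Lambda\cos Y\,\leq\,\Ex\cos X\,\Ex\cos Y .
\]
The average over the two signs is at least $\Ex\cos X\,\Ex\cos Y$ by Lemma~\ref{lem:lat}\,(i). So both terms converge to this product, and the limit is mixing.
\end{proof}

The only deep input is the roughness of the discrete Gaussian model, discovered by Fr\"ohlich and Spencer \cite{FS}. We use it in the following form. The model has a unique ergodic gradient Gibbs measure with zero tilt, see \cite[Theorem 9.1.1]{Sh} and \cite[Section 1.1]{BPR}. So $\nu_\kappa$ is the measure studied in \cite{BPR}. Let $f\in\T$. Let $f_\eps:\Z^2\to\R$ have zero sum and support in a ball of radius $O(1/\eps)$. Assume that $\eps^{-2-l}\nabla^lf_\eps$ is uniformly bounded for $l\leq2$ and that $\eps^{-2}f_\eps(x)-f(\eps x)\to0$ uniformly. By \cite[Theorem 1.1]{BPR}, for small $\kappa$ the Laplace transform of $\la m,f_\eps\ra$ converges to that of a centred Gaussian with variance $\|f\|_{-1}^2/\kappa_{\rm eff}$, where $\kappa_{\rm eff}/\kappa\to1$ as $\kappa\to0$. In particular, there is $\kappa_0>0$ such that
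\begin{equation}\label{eq:bpr}
\lim_{\eps\to0}\Var_{\nu_\kappa}\la m,f_\eps\ra\,\geq\,\frac1{2\kappa}\|f\|_{-1}^2\qquad\text{for }\kappa\leq\kappa_0 .
\end{equation}

\begin{thm}\label{thm:counter}
Let $\kappa\leq\kappa_0$ and $\beta>\max(4\pi^2/\kappa_0,\,4\kappa)$. The state $\mu$ of Lemma~\ref{lem:state} satisfies Condition~\ref{cond:basic} and has the following properties.
\begin{enumerate}
\item For $f\in\T$,
\[
\frac1{2\kappa}\|f\|_{-1}^2\,\leq\,\liminf_{\eps\to0}\Var F^\eps_f\,\leq\,\limsup_{\eps\to0}\Var F^\eps_f\,\leq\,\Big(\frac1\beta+\frac1\kappa\Big)\|f\|_{-1}^2 .
\]
\item $\bar a\geq\beta/2$.
\item There is no sequence $\eps\to0$ and no positive definite $a$ for which $\Phi^\eps$ converges to the stationary solution of \eqref{eq:she}. In particular, $\eps^{-2}\E$ does not converge in the sense of Mosco to any form $\E^a$ along any subsequence.
\end{enumerate}
\end{thm}

\begin{proof}
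Condition~\ref{cond:basic} holds by Lemma~\ref{lem:state}. Throughout, $\Lambda$ is a large box.

We have $\la\varphi,f^\eps\ra^2\leq|f^\eps|_{-1}^2|\nabla\varphi|^2$ and $\eps^2|f^\eps|^2_{-1}\to\|f\|_{-1}^2$. So Lemma~\ref{lem:lat}\,(iii) gives the upper bound in (i). It also shows that the squares of $F^\eps_f$ are uniformly integrable. For the lower bound, restrict $n$ to the subspace of gradients $\nabla m$ with $m=0$ outside $\Lambda$. Then $m$ is integer-valued and $q=\beta|\nabla(\varphi-m)|^2+\kappa|\nabla m|^2$. So $m$ has the law $\nu_{\Lambda,\kappa}$ and is independent of $\varphi-m$. By Lemma~\ref{lem:lat}\,(ii) and $\Lambda\uparrow\Z^2$,
\[
\Var F^\eps_f\,\geq\,\Var_{\nu_\kappa}\la m,\eps f^\eps\ra .
\]
Now \eqref{eq:bpr} completes the proof of (i).

For (ii) we use Proposition~\ref{prop:hom}\,(ii) with divergence-free fields. For a function $m$ on the faces of $\Z^2$, let $\nabla^\perp m(e)$ be its value on the face to the left of $e$ minus its value on the face to the right. Then $\nabla^*\nabla^\perp m=0$ and $\la\nabla^\perp m,\nabla^\perp m'\ra=\la\nabla m,\nabla m'\ra$, with $\nabla$ the gradient of the dual lattice. Let $g\in C_c^\infty(\R^2)$, let $g_\eps(x)=g(\eps x)$ at the centres $x$ of the faces, and put $K^\eps=\nabla^\perp g_\eps$. This approximates $K=(\partial_2g,-\partial_1g)$ in the sense of Proposition~\ref{prop:hom}\,(ii).

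Given $\varphi$, the variables $n(e)$ are independent, and differentiating \eqref{eq:pot} gives
\[
V'(\nabla\varphi(e))=\beta\big(\nabla\varphi(e)-\Ex[n(e)|\varphi]\big),\qquad c(e)=\beta-\beta^2\Var(n(e)|\varphi).
\]
Since $\la K^\eps,\nabla\varphi\ra=0$, the law of total variance yields, in the box $\Lambda$,
\begin{equation}\label{eq:hel}
\Ex\la K^\eps,cK^\eps\ra-\Var\la K^\eps,V'(\nabla\varphi)\ra\,=\,\beta|K^\eps|^2-\beta^2\Var\la K^\eps,n\ra .
\end{equation}

We estimate the last variance by duality. Let $\Pi$ be the orthogonal projection of $\R^{E(\Lambda)}$ onto the complement of the gradients of functions which vanish outside $\Lambda$. Integrating out $\varphi$ shows that $n$ has the weight $\exp(-\frac12\la n,Sn\ra)$ with $S=\kappa+\beta\Pi$. Let $n^*\in\Z^{E(\Lambda)}$ have the weight $\exp(-2\pi^2\la n^*,S^{-1}n^*\ra)$. Poisson summation gives
\[
\Ex\,e^{t\la K^\eps,n\ra}\,=\,e^{t^2\la K^\eps,S^{-1}K^\eps\ra/2}\;\Ex\cos\big(2\pi t\la S^{-1}K^\eps,n^*\ra\big).
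\]
Put $b=\beta+\kappa$. As $\Pi K^\eps=K^\eps$, we have $S^{-1}K^\eps=K^\eps/b$. The terms of order $t^2$ give
\[
\Var\la K^\eps,n\ra\,=\,\frac{|K^\eps|^2}b-\frac{4\pi^2}{b^2}\Var\la K^\eps,n^*\ra .
\]
Restrict $n^*$ to the subspace of fields $\nabla^\perp m$, where $m$ vanishes outside the faces contained in $\Lambda$. On it $S^{-1}=1/b$. So $m$ is a discrete Gaussian model on a box of the dual lattice, with parameter $\kappa^*=4\pi^2/b\leq\kappa_0$. By Lemma~\ref{lem:lat}\,(ii), $\Var\la K^\eps,n^*\ra$ is at least the variance of $\la m,-\Delta g_\eps\ra$ in this model. We let $\Lambda\uparrow\Z^2$ and apply \eqref{eq:bpr} with $f=-\Delta g$. Since $\|\Delta g\|_{-1}^2=\|K\|_{L^2}^2=\lim_\eps|K^\eps|^2$, we obtain
\[
\limsup_{\eps\to0}\,\limsup_{\Lambda\uparrow\Z^2}\Var\la K^\eps,n\ra\,\leq\,\Big(\frac1b-\frac{4\pi^2}{b^2}\cdot\frac1{2\kappa^*}\Big)\|K\|_{L^2}^2\,=\,\frac{\|K\|_{L^2}^2}{2b}.
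\]
With \eqref{eq:hel} and Proposition~\ref{prop:hom}\,(ii) this gives $\int K\cdot\bar aK\de x\geq\frac\beta2\|K\|_{L^2}^2$ for every $g$. By localisation, $k^\perp\cdot\bar ak^\perp\geq\frac\beta2|k|^2$ for all $k$, where $k^\perp=(k_2,-k_1)$. This is (ii).

Suppose now that $\Phi^\eps$ converges along some sequence to the stationary solution of \eqref{eq:she}. Then $a=\bar a$ by Theorem~\ref{thm:crit}\,(i). By uniform integrability and (ii), $\Var F^\eps_f$ converges along this sequence to a limit which is at most $\frac2\beta\|f\|_{-1}^2$. Since $\beta>4\kappa$, this contradicts (i). The statement on Mosco convergence follows from Remark~\ref{rem:mosco}.
\end{proof}

\begin{rem}
By Theorem~\ref{thm:counter}\,(i), Theorem~\ref{thm:dec} applies to this state. If every $\varrho_k$ is a Dirac mass, then $\Var\Gamma_0(f)\leq\frac2\beta\|f\|^2_{-1}$, and so $\Psi\neq0$ in every limit point. At least one of the two phenomena which our general theorems allow beyond \eqref{eq:she} therefore does occur. We expect that $\Psi=0$ and that \eqref{eq:system} has two components here, the second one describing the slow motion of the integer-valued surface. A proof would require showing that this surface has a strictly positive mobility, which we leave open.
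\end{rem}

\end{document}
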